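# The Jörgens–Calabi–Pogorelov problem in a half-space, without growth conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find all convex solutions of $\det D^2u=1$ in a half-space of $\mathbb R^n$ with boundary values $\frac12|x'|^2$, in every dimension and with no assumption at infinity. They form an explicit family with $n(n+1)/2$ parameters. We do the same for the right-hand side $x_n^\alpha$ in the sharp range $\alpha>-2$. Previous results required either $n=2$ or a growth condition.

## 1. Introduction

Let $n\ge2$ and $m=n-1$. Write the points of $\mathbb H=\mathbb R^m\times(0,\infty)$ as $X=(x,t)$. We study convex Alexandrov solutions $u\in C(\overline{\mathbb H})$ of

$$\det D^2u=f(t)\ \text{ in }\mathbb H,\qquad u(x,0)=\tfrac12|x|^2. \tag{1.1}$$

By the theorem of Jörgens, Calabi and Pogorelov, convex solutions of $\det D^2u=1$ in $\mathbb R^n$ are quadratic. This fails for (1.1) with $f=1$, as Savin's example [S3] shows:

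$$\frac{x_1^2}{2(1+t)}+\frac12(x_2^2+\dots+x_m^2)+\frac{t^2}2+\frac{t^3}6 .$$

To my knowledge, the best previous results on (1.1) are the following.

* For $f=t^\alpha$ with $\alpha\ge0$, Savin [S2, S3] proved that every solution with $u=O(|X|^{3+\alpha-\varepsilon})$ has the form $\frac12|x-t\nu|^2+\frac{t^{2+\alpha}}{(1+\alpha)(2+\alpha)}+bt$.
* Savin and Zhang [SZ] treated $-1<\alpha<0$ under two-sided growth bounds.
* Without growth conditions, the solutions were known only for $n=2$. See [F] for $f=1$, and Wang and Zhou [WZ] for $f=(a+bt)^\alpha$ with $\alpha>-2$. In the plane the partial Legendre transform makes the equation linear. Savin [S3] remarks that this approach does not seem to work in higher dimensions.

The introduction of [LLMZ] gives a recent account of related half-space results.

We solve the problem in all dimensions. Assume that $f$ is smooth and positive on $(0,\infty)$ and that, for some $\beta\in(0,1]$ and constants $K_j$,

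$$t(\log f)'\ge\beta-2,\qquad t^2(\log f)''\le2-\beta,\qquad |t^j(\log f)^{(j)}|\le K_j\quad(j\ge1). \tag{1.2}$$

This holds for $f=(a+bt)^\alpha$ with $a\ge0$, $b>0$, $\alpha>-2$, with $\beta=\min(1,2+\alpha)$. In particular it holds for $f=1$.

**Theorem 1.** *Let $n\ge2$ and assume (1.2). A convex function $u\in C(\overline{\mathbb H})$ solves (1.1) if and only if*

$$u(x,t)=\tfrac12(x-t\nu)\cdot(I+tB)^{-1}(x-t\nu)+G(t), \tag{1.3}$$

*where $\nu\in\mathbb R^m$, $B$ is a symmetric positive semidefinite $m\times m$ matrix, and $G\in C[0,\infty)$ satisfies*

$$G''=f(t)\det(I+tB),\qquad G(0)=0 .$$

**Corollary 2.** *Let $f=t^\alpha$. If $\alpha\le-2$, then (1.1) has no solution. If $\alpha>-2$ and $\liminf_{t\to\infty}u(0,t)/t^{3+\alpha}\le0$, then $B=0$. In particular, for $f=1$, a solution with $u(0,t)=o(t^3)$ is a quadratic polynomial.*

### Method and credits

The key idea comes from Savin's boundary localization theorem [S1]. One normalizes sections by affine maps that preserve the boundary hyperplane, and allows the boundary quadratic form to degenerate. One then proves, by compactness, a fixed improvement between comparable scales. We apply this idea to the maximal interior sections of a global solution, at all points and all scales. The improvement we obtain (Proposition 4.1) is that the tangential gradient images of these sections contract in every direction towards the boundary.

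The second ingredient is a change of variables in which the equation, with its boundary data built in, is concave and translation invariant. For $f=t^\alpha$ the concavity threshold is exactly $\alpha=-2$. This is related to the use of Legendre-type transforms and their level sets in the Monge–Ampère obstacle problem [S0, HTW, JTX].

The final step, blowing down a bounded subsolution and applying the strong maximum principle, follows a familiar pattern; compare [S3, §7] and [LLMZ].

### Quoted results

Besides John's lemma, the comparison principle and the linear maximum principles, we use only the following interior theory ([C1, C2]; see [F]).

**(A)** Suppose $0<\lambda\le\det D^2w\le\Lambda$ in an open convex set $O$. Then the contact set of $w$ with a supporting plane is a single point or has no extreme point in $O$.

**(B)** Suppose $O$ is convex, contains a ball of radius $1/R$, and has diameter at most $R$. Let $w$ be convex with $w=0$ on $\partial O$ and $\det D^2w=\varphi$, where $\log\varphi$ and all its derivatives are bounded. Then $w$ is smooth in $O$. On $\{w\le-\varepsilon\}$, the distance to $\partial O$ and the eigenvalues of $D^2w$ have positive lower bounds, and every derivative of $w$ is bounded. The bounds depend only on $n,R,\varepsilon$, the order of the derivative, and the bounds on $\varphi$.

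### Notation

Constants $c,C>0$ are *universal*: they depend only on $n,\beta,(K_j)$. We write $a\approx b$ for $ca\le b\le Ca$, and $\mathbb B_r$ for a ball of radius $r$. Put $\gamma=\beta/n\le\frac12$. By (1.2),

$$t^2f(t)\le (t/T)^\beta\, T^2f(T)\qquad(t\le T). \tag{1.4}$$

## 2. Normalized solutions

Until Section 7, a *solution* has boundary values $\frac12x\cdot P^{-1}x$ for some positive definite matrix $P$. Universal constants do not depend on $P$.

**Lemma 2.1.** *Let $D\subset\overline{\mathbb H}$ be bounded and convex with nonempty interior, and let $T=\sup_Dt$. If $\ell$ is affine and $0\le u-\ell\le h$ on $D$, then $|D|^2f(T)\le Ch^n$.*

*Proof.* Let $\mathcal E\subset D$ be the John ellipsoid. Its center has height at least $T/(n+1)$, so $f\approx f(T)$ on the concentric ellipsoid $\frac12\mathcal E$. By convexity, $|\partial u(\frac12\mathcal E)|\le Ch^n/|\mathcal E|$. ∎

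**Lemma 2.2.** *Every solution is smooth in $\mathbb H$, with $D^2u>0$. It is superlinear in $x$, uniformly for bounded $t$. If $\ell$ is a supporting affine function, the sets $\{u-\ell\le h\}$ are compact.*

*Proof.* Suppose $u(x_j,t_j)\le K|x_j|$ with $t_j$ bounded, $|x_j|\to\infty$ and $x_j/|x_j|\to e$. Convexity and continuity give $u(se,0)\le Ks$ for all $s>0$, which is false. This proves superlinearity.

For $h>0$ the set $\{u-\ell\le h\}$ contains a ball. If it also contains a point of large height $T$, then Lemma 2.1, applied to the convex hull, bounds $T^2f(T)$. By (1.4), $T$ is bounded. Superlinearity now shows that the set is compact.

The compact convex set $\{u=\ell\}$ has at most one point on $\partial\mathbb H$. If it were not a single point, it would therefore have an extreme point in $\mathbb H$, contrary to (A). So small sections at interior points are compactly contained in $\mathbb H$, and (B) applies. ∎

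### The partial Legendre transform

Let

$$v(y,t)=\max_x\,(x\cdot y-u(x,t)),\qquad A=D_y^2v,\qquad \rho=-v_{tt}.$$

The function $v$ is continuous on $\overline{\mathbb H}$ and smooth in $\mathbb H$. The map $(x,t)\mapsto(y,t)=(\nabla_xu,t)$ is a diffeomorphism of $\mathbb H$, and we identify corresponding points. We have

$$A=(D_x^2u)^{-1},\qquad \rho=1/u^{tt}=f\det A,\qquad v(y,0)=q(y):=\tfrac12y\cdot Py .$$

Upper indices denote the inverse matrix. We write $A_{pp}=p\cdot Ap$ and $\nabla=\nabla_y$.

The linearized operator is

$$\mathcal L=u^{ij}\partial_{X_i}\partial_{X_j}=\rho^{-1}\partial_t^2+A^{ij}\partial_{y_i}\partial_{y_j},$$

where the last expression is in the variables $(y,t)$. To see that the two expressions agree, linearize the identity $\det D^2u=\rho/\det A$, noting that a variation $\Phi$ of $v$ corresponds to the variation $-\Phi$ of $u$.

Let $\ell_X$ be the tangent affine function of $u$ at $X$, and define

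$$H=\min_{\partial\mathbb H}(u-\ell_X)=v-tv_t-q .$$

The minimum is attained at $(Py,0)$, and $H_t=t\rho$. The set

$$\Omega_X=\{u-\ell_X<H(X)\}$$

is the maximal interior section at $X$.

### Normalization

Put

$$Y=t^2\rho\,A^{-1}.$$

Given $(y_0,T)$, let $h=T^2\rho(y_0,T)$ and $M=Y(y_0,T)^{1/2}$. The *normalization at $(y_0,T)$* is

$$\tilde v(y,t)=h^{-1}\big[v(y_0+My,Tt)-q(y_0)-Py_0\cdot My\big]-t(\xi\cdot y+\eta),$$

where $\xi,\eta$ are chosen so that $\tilde v$ and $\nabla\tilde v$ vanish at $(0,1)$. It is the partial Legendre transform of

$$h^{-1}u\big(Py_0+hM^{-1}(x+t\xi),\,Tt\big)+\text{an affine function}.$$

This is again a solution, with $\tilde f(t)=f(Tt)/f(T)$, and $\tilde f$ satisfies (1.2) with the same constants. At corresponding points,

$$\tilde P=\frac{MPM}h,\quad \tilde A=\frac{MAM}h,\quad \tilde\rho=\frac{T^2\rho}h,\quad \tilde H=\frac Hh,\quad \tilde Y=M^{-1}YM^{-1}. \tag{2.1}$$

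We call a solution *normalized* if $v=0$, $\nabla v=0$, $A=I$ and $\rho=1$ at $(0,1)$. In that case $f(1)=1$, and $(y,t)=(0,1)$ corresponds to $X_0=(0,1)$.

**Lemma 2.3.** *There are universal $r_0\in(0,1)$ and $N\ge1$ with the following properties.*

*(a) For a normalized solution, $\mathbb B_c(X_0)\subset\Omega_{X_0}\subset\mathbb B_C$. On $\mathbb B_c(X_0)$ we have $D^2u\approx I$ and $H\approx1$, and every derivative of $u$ is universally bounded.*

*(b) For every solution, at every point,*

$$H\approx t^2\rho=tH_t,\quad -CA\le tA_t\le CA,\quad |t\rho_t|\le C\rho,\quad (\partial_pH)^2\le CHA_{pp},\quad P\le CA .$$

*If $A_{pp}(y,t)\le cH(y,t)$, then $A$ and $H$ change by a factor of at most $2$ between $(y,t)$ and $(y+p,t)$.*

*(c) For a normalized solution, in the cylinder $\mathcal C=\{|y|<r_0,\ 0<t\le1\}$,*

$$ct^NI\le A\le Ct^{-N}I,\qquad ct^N\le H\le Ct^{1/N}.$$

*On each set $\mathcal C\cap\{t\ge s\}$ with $s>0$, every derivative of $v$ is bounded uniformly over all normalized solutions.*

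*Proof.* (a) Let $T_*=\sup_{\Omega_{X_0}}t$. By John's lemma there is an affine map

$$\Psi(x,t)=(Qx+t\zeta+x_*,\,t/T_*)$$

such that $O=\Psi(\Omega_{X_0})$ lies in $\{|x|<1,\ 0<t<1\}$ and contains a ball of radius $c$. Define $U$ by $U\circ\Psi=\lambda(u-\ell_{X_0})$, with $\lambda>0$ chosen so that

$$\det D^2U=f(T_*t)/f(T_*)\le t^{\beta-2}.$$

Then $U=\hat H:=\lambda H(X_0)$ on $\partial O$, and $\hat H\ge c$ by Lemma 2.1.

For large universal $C_1$, the function $w=t^\gamma(|x|^2-C_1)$ is convex in $O$ and

$$\det D^2w=2^mt^{\beta-2}\big[\gamma(1-\gamma)(C_1-|x|^2)-2\gamma^2|x|^2\big]\ge t^{\beta-2}.$$

By comparison, $\hat H-U\le C_1t^\gamma$ in $O$. Hence $\hat H\approx1$, and $t\ge c$ on $\{U<\hat H/2\}$. In particular $T_*\approx1$. The set $\{U<\hat H/2\}$ contains a translate of $\frac12O$, so (B) applies to it. This gives the estimates in (a) for $U$ near $\Psi(X_0)$.

It remains to control $\lambda$ and $\Psi$. At $\Psi(X_0)$ we have $U^{tt}=1/(\lambda T_*^2)$ and $Q^TD_x^2U\,Q=\lambda I$. So $\lambda\approx1$, and $Q,Q^{-1}$ are bounded. Both $0$ and $X_0$ lie in $\overline{\Omega}_{X_0}$, so $x_*$ and $\zeta$ are bounded. Finally $\ell_{X_0}=H(X_0)(t-1)$, and (a) follows.

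(b) All the statements are invariant under (2.1), so it suffices to check them at $(0,1)$ for a normalized solution. By (a), all derivatives of $v$ are bounded in a universal neighborhood of $(0,1)$. This gives everything except $P\le CI$. For that, convexity and (a) give $\{u-\ell_{X_0}<2H(X_0)\}\subset\mathbb B_C$, and this set contains $\{(x,0):\frac12x\cdot P^{-1}x<H(X_0)\}$.

(c) The power bounds follow by integrating (b) in $t$ from $t=1$. Normalizing at points of $\mathcal C\cap\{t\ge s\}$ then bounds all derivatives of $\rho=-v_{tt}$ there. Integrating twice from $t=1$ bounds all derivatives of $v$. ∎

## 3. Preliminary estimates

**Lemma 3.1.** *Let $U=u-\ell\ge0$ with $\ell$ affine. Suppose $U\le h$ at $X=(x,t)\in\mathbb H$, at some point of $\partial\mathbb H$, and at some point of height $T\ge t$. Then*

$$U\le Ch\ \text{ on }\Omega_X,\qquad H(X)\le Ch\,(t/T)^\gamma .$$

*Proof.* Normalize at $X$. On the segment from $X$ to the boundary point we have $0\le U\le h$. Since $D^2U\ge cI$ on $\mathbb B_c(X)$, this forces $h\ge c$.

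The affine function $\ell_X-\ell$ is at most $h$ at $X$ and at least $-C$ on $\mathbb B_c(X)$. Its slope is therefore at most $Ch$, and so $U\le Ch$ on $\Omega_X$.

The convex hull of $\mathbb B_c(X)$ and the point of height $T$ has volume at least $cT$. By (1.4) and Lemma 2.1, $T^\beta\le T^2f(T)\le Ch^n$. ∎

**Lemma 3.2.** *Every solution satisfies $A\ge P$. In particular $P\le I$ for normalized solutions.*

*Proof.* Let $X_0=(0,1)$ and $V=u-\ell_{X_0}+H(X_0)$. Apply Lemma 3.1 to $u-\ell_{X_0}$ with $h=V(X)$ and $T=\max(t,1)$. This gives $H\le CVt^\gamma$ everywhere. Hence

$$\mathcal L\log V\le \frac nV,\qquad \mathcal Lt^\gamma=-\frac{\gamma(1-\gamma)t^\gamma}{t^2\rho}\le-\frac cV .$$

So $\Theta=\log(V/H(X_0))+Ct^\gamma$ is a nonnegative supersolution, and it tends to infinity at infinity.

For $a\in\mathbb R^m$ let

$$\Phi=u(x+a,t)+u(x-a,t)-2u(x,t)-a\cdot P^{-1}a .$$

Then $\mathcal L\Phi\ge0$ by concavity of $\log\det$, and $\Phi=0$ on $\partial\mathbb H$. Also $\Phi$ is bounded, since $D_x^2u\le CP^{-1}$ by Lemma 2.3(b). The maximum principle gives $\Phi\le\varepsilon\Theta$ for every $\varepsilon>0$. Thus $\Phi\le0$, and $D_x^2u\le P^{-1}$. ∎

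**Lemma 3.3.** *Let $A_i,H_i$ be the values of $A,H$ at $(y_i,t)$, for $i=0,1$. Suppose $K\ge1$ and*

$$v(y_1,t)-v(y_0,t)-\nabla v(y_0,t)\cdot(y_1-y_0)\le KH_0 .$$

*Then, with constants depending also on $K$,*

$$H_1\approx H_0,\qquad A_1\approx A_0,\qquad (y_1-y_0)\cdot A_0(y_1-y_0)\le CH_0 .$$

*Proof.* In this proof constants may depend on $K$. Normalize at $(y_0,t)$. Then $v(y,1)\ge c|y|-C$, so $|y_1|\le C$. Let $X_i$ correspond to $(y_i,1)$, and put $U=u-\ell_{X_1}$. The hypothesis says exactly that $U(X_0)\le KH_0$.

By Lemma 2.3(a) at $X_1$, we have $H\approx H_1$ on $\{U<c_0H_1\}$ for a universal $c_0$. So either $H_0\approx H_1$ or $c_0H_1\le KH_0$. In both cases $H_1\le C$, and hence $h:=KH_0+H_1\approx1$.

By Lemma 2.3(b), there are universal $C_2,N'$ such that for $T\ge1$,

$$\min_xU(x,T)=\int_1^T(T-s)\rho(y_1,s)\,ds\le C_2H_1T^{N'} .$$

If $C_2H_1<h$, choose $T>1$ with $C_2H_1T^{N'}=h$. Lemma 3.1 at $X_0$ gives $H_0\le ChT^{-\gamma}$, so $T\le C$. Thus $H_1\ge c$ in every case.

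Lemma 3.1 and convexity also give

$$\Omega_{X_0}\subset\{U\le Ch\}\subset X_1+C(\Omega_{X_1}-X_1).$$

So $\Omega_{X_1}$ contains a ball of radius $c$. By Lemma 2.3(a) at $X_1$, every horizontal chord $(a,0)$ of $\Omega_{X_1}$ satisfies $a\cdot A_1^{-1}a\le CH_1$. Hence $A_1\ge cI$. Since $\det A_1=\rho(y_1,1)\approx H_1\le C$, we get $A_1\approx I$. ∎

We next expand $v$ at $t=0$. Let $\chi''=-f$ with $\chi(0)=\chi(1)=0$. This function exists by (1.4), and $0\le\chi\le C$ on $[0,1]$ if $f(1)=1$. Put

$$F=v-q-\chi(t)\det P .$$

By Lemma 3.2, $F$ is convex in $y$ and concave in $t$. Also $F(y,0)=0$.

**Lemma 3.4.** *The limit $\psi(y)=\lim_{t\downarrow0}F(y,t)/t$ is a finite convex function. Put $E=t\psi-F$. Then for $t\le T$,*

$$0\le E(y,t)\le C(t/T)^{1+\gamma}H(y,T), \tag{3.1}$$

$$H(y,t)\le C(t/T)^{1+\gamma}H(y,T)+\det P\int_0^tsf(s)\,ds. \tag{3.2}$$

*Proof.* By concavity the limit exists in $(-\infty,\infty]$, and

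$$E(y,t)=\int_0^t(t-s)\,\rho\,\Big(1-\frac{\det P}{\det A}\Big)(y,s)\,ds .$$

So $E$ transforms like $H$ under normalization. The same is true of the last term of (3.2), since $f\det P=\rho\det P/\det A$. We may therefore assume that $v$ is normalized and $(y,T)=(0,1)$.

Concavity in $t$ gives $-Ct\le F\le C$ in $\mathcal C$. Suppose that $|F|\le Ct^\sigma$ on $\mathbb B_{4r}\times(0,1]$, for some $\sigma\in[0,1]$ and universal $r\le r_0/4$. Then $|\nabla F|\le Ct^\sigma$ on $\mathbb B_{2r}$. Hence $\nabla v(\cdot,t)$ maps $\mathbb B_{2r}$ into $P\mathbb B_{2r}+\mathbb B_{Ct^\sigma}$. Since $P\le I$, comparing volumes gives

$$0\le\int_{\mathbb B_{2r}}(\det A-\det P)\,dy\le Ct^\sigma .$$

Thus $J(t)=\int_{\mathbb B_{2r}}F(y,t)\,dy$ satisfies

$$0\le-J''\le Ct^{\beta-2+\sigma},\qquad J(0)=0. \tag{3.3}$$

With $\sigma'=\min(1,\sigma+\beta/2)$ we get

$$J(t)\le tJ(1)+C\int_0^1\min(t,s)\,s^{\beta-2+\sigma}\,ds\le Ct^{\sigma'} .$$

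The function $F+Ct$ is nonnegative and convex in $y$. So the mean value inequality gives $|F|\le Ct^{\sigma'}$ on $\mathbb B_r\times(0,1]$.

Starting from $\sigma=0$, we reach $\sigma=1$ in finitely many steps. For a universal $r$, the functions $F(\cdot,t)/t$ are then uniformly bounded and Lipschitz on $\mathbb B_{2r}$. So are $\psi$ and $E(\cdot,t)/t$. By (3.3) with $\sigma=1$,

$$\int_{\mathbb B_{2r}}\frac{E(y,t)}t\,dy\le\int_0^t|J''|\le Ct^\beta .$$

A bounded nonnegative Lipschitz function with this integral is at most $Ct^{\beta/(m+1)}=Ct^\gamma$ at the origin. This proves (3.1).

Finally,

$$H=(tE_t-E)+\det P\int_0^tsf(s)\,ds,$$

and $tE_t-E\le E(y,2t)$ because $E$ is nonnegative and convex in $t$. This gives (3.2) for $t\le\frac12$. For $t\ge\frac12$ it follows from $H_t>0$. ∎

## 4. Contraction between scales

The following is our counterpart of the doubling lemma in [S1].

**Proposition 4.1.** *There is a universal $\delta\in(0,1)$ such that every solution satisfies*

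$$Y(y,t)\le C(t/T)^\delta\,Y(y,T)\qquad(t\le T). \tag{4.1}$$

*Proof.* It suffices to find a universal $\theta\in(0,1)$ such that $Y(0,\theta)\le\frac12I$ for all normalized solutions. Indeed, (2.1) then gives $Y(y,\theta T)\le\frac12Y(y,T)$ in general. We iterate this, and use Lemma 2.3(b) at the intermediate heights.

Suppose there is no such $\theta$. After rotations, there are normalized solutions $v_k$, with data $f_k,P_k$, and heights $t_k\to0$ such that

$$(A_k)_{11}(0,t_k)\le CH_k(0,t_k). \tag{4.2}$$

We restrict all functions to the line $y=se_1$, and put $d_k=(H_k/(A_k)_{11})^{1/2}$. We have $t\psi_k=F_k+E_k$, where $0\le(F_k)_{11}\le(A_k)_{11}$ and $0\le E_k\le CH_k$. So Lemma 2.3(b) gives, for every $(s,t)$:

$(*)$ *On the interval $|s'-s|\le c\,d_k(s,t)$, the function $\psi_k$ is within $CH_k(s,t)/t$ of an affine function.*

*Step 1: $\psi_k$ becomes affine near $0$.* Let $a_k=(P_k)_{11}$. Since $P_k\le I$, we have $\det P_k\le a_k$. By Lemma 3.2, (4.2), (3.2) and (1.4),

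$$a_k\le CH_k(0,t_k)\le C\big(t_k^{1+\gamma}+a_kt_k^\beta\big).$$

For large $k$ it follows that $a_k$, $\det P_k$ and $H_k(0,t_k)$ are all at most $Ct_k^{1+\gamma}$.

By (4.2), $d_k(0,t_k)\ge c$. Also $\psi_k=F_k(\cdot,1)+E_k(\cdot,1)$ is universally bounded near $0$. By $(*)$ at $(0,t_k)$, a subsequence of $\psi_k$ converges uniformly on $[-c,c]$ to an affine function $\lambda$ with $|\lambda(0)|\le C$. Reflecting if necessary, assume $\lambda'\le0$. Define

$$b_*=\sup\{b:\ \psi_k\to\lambda\text{ uniformly on }[0,b]\}\ \ge c .$$

For fixed $b\in(0,b_*)$ and fixed $t\in(0,1]$, since $a_k\to0$ and $\det P_k\to0$,

$$v_k(s,t)=t\lambda(s)-E_k(s,t)+o(1)\quad\text{uniformly for }s\in[0,b]. \tag{4.3}$$

*Step 2: $b_*$ is finite.* Taking $t=1$ in (4.3) gives $v_k(\cdot,1)\le C$ on $[0,b]$ for large $k$. By Lemma 3.3 with $y_0=0$, we get $b\le C$ and $H_k(\cdot,1)\approx1$ on $[0,b]$. So $b_*<\infty$. By Lemma 2.3(b) and (3.2),

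$$ct^N\le H_k(s,t)\le Ct^{1+\gamma}+o(1)\qquad(s\in[0,b]). \tag{4.4}$$

The constants here and below do not depend on $b$ or $t$.

*Step 3: the affine interval extends.* Let $s_k$ minimize $v_k(\cdot,t)-t\lambda$ on $[0,b]$. For $s\in[0,b]$ we have $(\partial_1v_k(s_k,t)-t\lambda')(s-s_k)\ge0$. By (4.3) and the lower bound in (4.4), for large $k$,

$$v_k(s,t)-v_k(s_k,t)-\partial_1v_k(s_k,t)(s-s_k)\le E_k(s_k,t)+o(1)\le CH_k(s_k,t).$$

Apply Lemma 3.3 at $(s_k,t)$, once with $s=0$ and once with $s=b$. This gives

$$b\le Cd_k(s_k,t)\le Cd_k(b,t).$$

Now use $(*)$ at $(b,t)$, together with (4.4). For a universal $c_*\in(0,1)$, the function $\psi_k$ is within $Ct^\gamma+o(1)$ of an affine function on $[(1-c_*)b,(1+c_*)b]$. On the left half of this interval $\psi_k\to\lambda$. Therefore

$$\limsup_{k\to\infty}\ \sup_{[0,(1+c_*)b]}|\psi_k-\lambda|\le Ct^\gamma .$$

Since $t$ is arbitrary, $(1+c_*)b\le b_*$. Letting $b\uparrow b_*$ gives a contradiction. ∎

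## 5. The linearized equation

For a normalized solution, write

$$L=\rho\mathcal L=\partial_t^2+t^{-2}Y_{ij}\partial_{y_i}\partial_{y_j}.$$

By Proposition 4.1, $0<t^{-2}Y\le Ct^{\delta-2}I$ in $\mathcal C$. So there is a universal $C_0$ such that, for any $y_0$,

$$L\big(|y-y_0|^2+C_0t^\delta\big)\le0,\qquad L\big(t|y|^2-C_0t^{1+\delta}\big)\le0\quad\text{in }\mathcal C. \tag{5.1}$$

Also $Lt=0$. The weak maximum principle holds in subcylinders of $\mathcal C$, since $Lt^2=2$.

**Lemma 5.1.** *Let $0<r<r_0$ and $0<s\le1$. Let $\Phi$ be smooth with $L\Phi\ge0$ on $\overline{\mathbb B}_r\times(0,s]$.*

*(a) Suppose $\Phi\to0$ uniformly as $t\to0$, and $\Phi\le t^{-J}$ for some $J\ge1$. Then $\Phi\le Ct$ on $\mathbb B_{r/4}\times(0,s]$, where $C$ depends only on $r,s,J$ and universal constants.*

*(b) Suppose $\Phi\le\mu t$, and $\Phi(\cdot,s)\le\mu's$ with $\mu'\le\mu$. Then*

$$\frac{\Phi(y,t)}t\le\mu'+(\mu-\mu')\frac{|y|^2+C_0s^\delta}{r^2}.$$

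*Proof.* (b) By (5.1), the function

$$\mu't+(\mu-\mu')\,r^{-2}\,t\big(|y|^2+C_0(s^\delta-t^\delta)\big)$$

is a supersolution. It dominates $\Phi$ on the boundary of the cylinder.

(a) Let $S(r',s')=\sup_{\mathbb B_{r'}\times(0,s']}\Phi^+$, which is finite for $r'\le r$ and $s'\le s$. For $|y_0|\le r'-\varepsilon$, compare $\Phi$ on $\mathbb B_\varepsilon(y_0)\times(0,s')$ with

$$S(r',s')\Big(\frac t{s'}+\frac{|y-y_0|^2+C_0t^\delta}{\varepsilon^2}\Big).$$

This gives

$$\Phi(y_0,t)\le S(r',s')\Big(\frac t{s'}+\frac{C_0(s')^\delta}{\varepsilon^2}\Big)\qquad(t\le s'). \tag{5.2}$$

First take $s'=\min\{s,(\varepsilon^2/4C_0)^{1/\delta}\}$. Use (5.2) for $t\le s'/4$, and use $\Phi\le t^{-J}$ for $t\ge s'/4$. We obtain

$$S(r'-\varepsilon,s)\le\tfrac12S(r',s)+C\varepsilon^{-2J/\delta}.$$

Iterate along the radii $r-\frac r2\sigma^i$, $i\ge0$, where $\sigma^{2J/\delta}=\frac34$. This gives $S(r/2,s)\le C\sum_i(2/3)^i\le C$.

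Next let $s_j=2^{-j}s$, $R_0=r/2$ and $R_{j+1}=R_j-\varepsilon_02^{-j\delta/4}$, with $\varepsilon_0$ chosen so that $R_j\downarrow r/4$. By (5.2),

$$S(R_{j+1},s_{j+1})\le\tfrac12\big(1+C2^{-j\delta/2}\big)S(R_j,s_j).$$

Hence $S(r/4,s_j)\le C2^{-j}$, which is the claim. ∎

## 6. A concave equation and global localization

We use two families of subsolutions. The first is classical. If $\xi(t)\in\mathbb R^m$ is affine in $t$, then $u(x+\varepsilon\xi(t),t)$ solves the same equation as $u$. Differentiating twice in $\varepsilon$ and using concavity of $\log\det$ gives

$$\mathcal L\big(\xi(t)\cdot A^{-1}\xi(t)\big)\ge0. \tag{6.1}$$

This will bound $A$ from below. To bound $A$ from above, define for $p\in\mathbb R^m$

$$Z_p=A_{pp}-P_{pp}+\frac{(\partial_pH)^2}{t^2\rho}.$$

Under normalization, $\tilde Z_p=Z_{Mp}/h$. By Lemmas 2.3(b) and 3.2, $0\le Z_p\le CA_{pp}$.

Since $tH_t\approx H$, the map $(y,t)\mapsto(y,z)=(y,H(y,t))$ is a diffeomorphism of $\mathbb H$. Define

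$$g(y,z)=\max_{t>0}\frac{v(y,t)-q(y)-z}{t}.$$

The $t$-derivative of the quotient is $(z-H)/t^2$. So the maximum is attained exactly where $H(y,t)=z$. At corresponding points, differentiation gives

$$g_z=-\frac1t,\qquad \nabla g=\frac{\nabla F}t,\qquad g_{zz}=\frac1{t^3\rho},\qquad g_{zp}=-\frac{\partial_pH}{t^3\rho},\qquad g_{pp}=\frac{Z_p}t. \tag{6.2}$$

Let $\hat P=\operatorname{diag}(P,0)$ and $\Gamma=D^2g-g_z\hat P$. By (6.2), the Schur complement of the entry $g_{zz}$ in $\Gamma$ is $A/t$. Hence $\Gamma>0$ and $\det\Gamma=t^{-n-2}\det A/\rho$.

Put $\omega(t)=(t^2f(t))^{-1/n}$ and $\kappa(\tau)=\tau\,\omega(1/\tau)$. Then

$$\frac{\det\Gamma}{\kappa(-g_z)^n}=\frac{f\det A}{\rho}. \tag{6.3}$$

So $g$ solves

$$\mathcal F[g]:=\det{}^{1/n}\big(D^2g-g_z\hat P\big)-\kappa(-g_z)=0 .$$

By (1.2), at $\tau=1/t$,

$$\frac{n\kappa''}{\kappa}=\frac{nt^4\omega''}{\omega}\ge-t^4\big(\log(t^2f)\big)''\ge\beta t^2. \tag{6.4}$$

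Thus $\mathcal F$ is concave on the convex set $\{\Gamma>0,\ g_z<0\}$. It is also invariant under translations in $y$.

Let $\mathcal M$ be the linearization of $\mathcal F$ at $g$. Identity (6.3) holds locally for any smooth $v$ with $A>0$ and $\rho>0$, whether or not it is a solution. A variation $\Phi$ of $v$ produces the variation $\Phi/t$ of $g$. Linearizing the logarithm of (6.3) at a solution, where both sides are identically $1$, gives

$$\mathcal L\Phi=\frac n\kappa\,\mathcal M(\Phi/t). \tag{6.5}$$

Differentiating $\mathcal F[g]=0$ twice in the direction $p$ gives $\mathcal Mg_{pp}\ge\kappa''g_{zp}^2$. By (6.2), (6.4) and (6.5),

$$\mathcal LZ_p\ge\beta\Big(\frac{\partial_pH}{t^2\rho}\Big)^2. \tag{6.6}$$

**Proposition 6.1 (localization at all scales).** *There is a universal $r_1>0$ such that, for every solution and every $(y_0,T)\in\mathbb H$,*

$$A(y,t)\ge c\,\frac tT\,A(y_0,T),\qquad Z_p(y,t)\le C\,\frac tT\,A_{pp}(y_0,T)$$

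*whenever $0<t\le T$ and $|Y(y_0,T)^{-1/2}(y-y_0)|<r_1$.*

*Proof.* Normalize at $(y_0,T)$, and take $|p|=1$.

The function $t^2p\cdot A^{-1}p$ is a subsolution by (6.1). It is at most $Ct^{-N}$ in $\mathcal C$. Since $A\ge P>0$, it tends to $0$ uniformly as $t\to0$. Lemma 5.1(a) bounds it by $Ct$, which is the first inequality.

For the second inequality we use difference quotients, so that no boundary regularity is needed. For $0<\varepsilon<r_0/4$ let

$$D_\varepsilon(y,z)=\frac{g(y+\varepsilon p,z)+g(y-\varepsilon p,z)-2g(y,z)}{\varepsilon^2},\qquad \Phi_\varepsilon(y,t)=t\,D_\varepsilon(y,H(y,t)).$$

By concavity and translation invariance, $\mathcal MD_\varepsilon\ge0$. So $L\Phi_\varepsilon\ge0$ by (6.5).

Let $|y|\le r_0/2$, $|y'-y|\le\varepsilon$ and $t\le s_0$, where $s_0$ is small and universal. Define $t'$ by $H(y',t')=H(y,t)$. By Lemma 2.3(c), $ct^{N^2}\le t'\le1$. Hence

$$g_{pp}(y',H(y,t))=Z_p(y',t')/t'\le Ct^{-J}$$

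for a universal $J$. Therefore $0\le\Phi_\varepsilon\le Ct^{-J}$, uniformly in $\varepsilon$.

For $t'\le1$, the convex functions $F(\cdot,t')/t'$ lie between $F(\cdot,1)$ and $\psi$. So $\nabla g=\nabla F/t'$ is bounded at all the points just considered. For fixed $\varepsilon$, it follows that $D_\varepsilon$ is bounded there, and $\Phi_\varepsilon\to0$ uniformly as $t\to0$.

Lemma 5.1(a) now gives $\Phi_\varepsilon\le Ct$ on $\mathbb B_{r_0/8}\times(0,s_0]$, with $C$ independent of $\varepsilon$. Letting $\varepsilon\to0$ gives $Z_p\le Ct$ there. For $s_0\le t\le1$ the bound follows from Lemma 2.3(c). ∎

## 7. Proofs of the main results

### Proof of Theorem 1

Let $u$ solve (1.1), so that $P=I$.

*Step 1: blow-down.* By Proposition 6.1, $A(0,T)/T\le CA(0,1)$ for $T\ge1$. Choose $T_k\to\infty$ such that

$$A(0,T_k)/T_k\to B\ge0 .$$

Let $M_k=Y(0,T_k)^{1/2}$. By Proposition 4.1, $\|M_k^{-1}\|\to0$. Hence

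$$(M_k^{-1}y,\ t/T_k)\to(0,0)\quad\text{for every fixed }(y,t)\in\mathbb H. \tag{7.1}$$

So Proposition 6.1 at $(0,T_k)$ applies to any fixed point once $k$ is large. In the limit we obtain

$$A\ge c\,tB\ \text{ in }\mathbb H,\qquad b(p):=\sup_{\mathbb H}Z_p/t<\infty. \tag{7.2}$$

Let $v_k$ be the normalization at $(0,T_k)$, with operator $L_k$. By Lemma 2.3(c), we may assume that $P_k$ converges and that $v_k$ converges smoothly on compact subsets of $\mathcal C$. Then $H_k\to H_\infty$ and $L_k\to L_\infty$, where $L_\infty$ is locally uniformly elliptic with smooth coefficients.

*Step 2: $A\le I+tB$.* Fix $p$, and let

$$\Phi_k(y,t)=T_k^{-1}Z_p(M_ky,T_kt).$$

This is the function $Z_{p_k}$ of $v_k$, where $p_k=(A(0,T_k)/T_k)^{1/2}p\to B^{1/2}p$. So $\Phi_k$ converges locally smoothly in $\mathcal C$ to a function $\Phi$. It satisfies $\Phi\le b(p)t$ and $L_\infty\Phi\ge0$.

We claim that $\Phi\equiv b(p)t$. If not, the strong maximum principle gives $\Phi<b(p)t$ throughout the interior of $\mathcal C$. Take $r=r_0/2$ and $s<1$ with $C_0s^\delta\le r^2/2$. For some $\eta>0$ and all large $k$,

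$$\Phi_k(\cdot,s)\le(b(p)-\eta)s\quad\text{on }\overline{\mathbb B}_r .$$

Apply Lemma 5.1(b) to $\Phi_k$ at the points in (7.1), and let $k\to\infty$. We get $Z_p/t\le b(p)-\eta/2$ everywhere in $\mathbb H$. This contradicts the definition of $b(p)$ and proves the claim.

In particular $L_\infty\Phi=0$. Passing to the limit in (6.6) shows that the derivative of $H_\infty$ in the direction $B^{1/2}p$ vanishes. So the gradient term in $\Phi_k$ tends to zero, and

$$\frac{A_{pp}(M_ky,T_kt)-|p|^2}{T_kt}\to b(p)\quad\text{locally uniformly in }\mathcal C .$$

Evaluating at $(0,1)$ gives $b(p)=p\cdot Bp$. This holds for every $p$, and $A_{pp}-|p|^2\le Z_p\le b(p)t$. Together with Lemma 3.2, we conclude that

$$I\le A\le I+tB\ \text{ in }\mathbb H,\qquad \frac{A(M_ky,T_kt)}{T_kt}\to B\ \text{ locally uniformly in }\mathcal C. \tag{7.3}$$

*Step 3: $A\ge I+tB$.* Let $R=I+tB$. By (7.3), $A$ is the identity on $\ker B$, so it preserves $\operatorname{range}B$. It is therefore enough to compare $A$ and $R$ on $\operatorname{range}B$. For $p\in\operatorname{range}B$ put

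$$W=Rp\cdot A^{-1}Rp-p\cdot Rp .$$

Then $\mathcal LW\ge0$, by (6.1) and $\mathcal Lt=0$.

There is $\mu>0$ with $W\le\mu t$ in $\mathbb H$. For $t\le1$ this follows from $A\ge I$. For $t\ge1$ it follows from $A\ge cR$, which is a consequence of (7.2) and $A\ge I$.

Let $W_k(y,t)=T_k^{-1}W(M_ky,T_kt)$. Then $L_kW_k\ge0$ and $W_k\le\mu t$. Since $B$ is invertible on its range, (7.3) shows that $W_k\to0$ locally uniformly in $\mathcal C$.

Fix $s\in(0,1)$ and $r=r_0/2$. Apply Lemma 5.1(b) to $W_k$, with $\mu'=o(1)$, at the points in (7.1). In the limit,

$$W/t\le\mu C_0s^\delta/r^2\quad\text{in }\mathbb H .$$

Letting $s\to0$ gives $W\le0$. So $A^{-1}\le R^{-1}$ on $\operatorname{range}B$, and hence $A\ge R$.

*Step 4: conclusion.* We have shown that $A=I+tB$. So

$$v=\tfrac12y\cdot(I+tB)y+\zeta(t)\cdot y-G(t),$$

with $\zeta,G$ continuous on $[0,\infty)$ and zero at $t=0$. The equation $-v_{tt}=f\det A$ gives $\zeta=t\nu$ and $G''=f\det(I+tB)$. Inverting the partial Legendre transform gives (1.3).

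Conversely, let $u$ be given by (1.3). Then $D_x^2u=(I+tB)^{-1}>0$, and its Schur complement in $D^2u$ is $G''>0$. So $u$ is convex and $\det D^2u=G''/\det(I+tB)=f$. It is continuous on $\overline{\mathbb H}$ and has the required boundary values. ∎

### Proof of Corollary 2

Let $\alpha>-2$ and $B\ne0$. Then $G''\ge t^{1+\alpha}\operatorname{tr}B$. Since $3+\alpha>1$ and $u(0,t)\ge G(t)$, we get $\liminf_{t\to\infty}u(0,t)/t^{3+\alpha}>0$.

Now let $\alpha\le-2$, and suppose that $u$ is a solution. Lemma 2.1 still holds, because its proof uses only the bound on $|tf'/f|$. Let

$$\varepsilon(s)=s+\sup_{\mathbb B_1\times[0,s]}\big|u-\tfrac12|x|^2\big|,$$

which tends to $0$ as $s\to0$. For small $s$, the oscillation of $u$ on $\mathbb B_{\sqrt\varepsilon}\times(0,s)$ is at most $3\varepsilon$. Lemma 2.1 gives $\varepsilon^{n-1}s^{2+\alpha}\le C\varepsilon^n$. Hence $1\le s^{2+\alpha}\le C\varepsilon(s)$, which is impossible for small $s$. ∎
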